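\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Rexp}{\mathbb R_{\exp}}
\newcommand{\Texp}{T_{\exp}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\etd}{etd}
\DeclareMathOperator{\ecl}{ecl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title[Axioms of bounded rank for real exponentiation]{On axioms of bounded quantifier rank\\ for real exponentiation}
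\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C10, 03C64, 03D35, 12L12}
\keywords{Exponentiation, axiomatizability, quantifier rank, predimension}

\begin{document}

\begin{abstract}
We prove that the intermediate value, Rolle and extreme value schemes for exponential terms do not axiomatize the real exponential field, and that no other axiom schemes of bounded quantifier rank do. For every $k$ we construct an exponential subfield of $\R$ which is elementary for formulas of quantifier rank at most $k$, and in which $\Z$ is definable with $k+1$ quantifiers. Every set of true axiom schemes of bounded rank therefore generates an undecidable theory. We also show that the quantifier rank hierarchy of definable functions of one variable is strict. All results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Tarski's theorem \cite{Tarski}, every first-order truth about the ordered field of real numbers follows from the ordered field axioms and the intermediate value property for polynomials in one variable. His question about the real exponential field $\Rexp$ led to a search for a comparable description of its complete theory $\Texp$. The first candidates are the theorems of one-variable calculus, stated for exponential terms. Exponential fields with properties of this kind were studied by Dahn and Wolter \cite{DW} and by van den Dries \cite{vdD}. The intermediate value and extreme value schemes have since been used in the theory of exponential integer parts \cite{BR,Kov}. To our knowledge, it has remained open whether such schemes axiomatize $\Texp$.

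The known positive results involve more complicated axioms. Wilkie \cite{Wilkie} proved that $\Texp$ is model complete, so it has a $\forall\exists$ axiomatization, but this gives no bound on the number of existential quantifiers. Under Schanuel's conjecture, Macintyre and Wilkie \cite{MW} obtained recursive axioms, which refer to systems of equations of all sizes. Under the same conjecture, Berarducci and Gallinaro \cite{BG} showed that it suffices to take the differential equation of $\exp$ and the least upper bound scheme for all formulas.

In this paper we show that axioms of unbounded complexity cannot be avoided. Let $T_k$ be the set of all sentences $\forall\bar x\,\varphi$ true in $\Rexp$ such that $\varphi$ has quantifier rank at most $k$. The tuple $\bar x$ may have any length, and the terms may be nested to any depth. The one-variable schemes above are contained in $T_2$. We prove that $T_k$ does not imply $T_{k+1}$ (Corollary \ref{cor:strict}). The sentence which separates them says that the system
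\begin{equation}\label{eq:system}
x_i+\sum_{j=1}^{2m}a_{ji}\exp(a_{j1}x_1+\dots+a_{jm}x_m)=b_i\qquad(i=1,\dots,m),
\end{equation}
where $m=k+1$, has a solution for every choice of coefficients.

In fact $T_k$ has a model $F\subset\R$ in which $\Z$ is the set of those $t$ for which a system \eqref{eq:system}, with $b_1+t$ in place of $b_1$, has no solution (Theorem \ref{thm:main}). It follows that every subtheory of $T_k$ is undecidable (Corollary \ref{cor:undec}). Adding the logarithm, or any finite list of definable functions, to the language does not make an axiomatization of bounded rank possible (Theorem \ref{thm:language}).

The same construction measures the failure of quantifier elimination in $\Rexp$, for which see \cite{Gabrielov}. For every $k\ge1$ we obtain an analytic function of one variable which is definable with $k$ existential quantifiers, but not by any formula of smaller rank (Theorem \ref{thm:function}).

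Our tool is the Schanuel predimension $\delta$, in the form developed by Kirby \cite{Kirby} from the theorem of Ax \cite{Ax} and the ideas of Hrushovski and Zilber \cite{Hru,Zilber}. Shkop \cite{Shkop} has used it to construct many real closed exponential subfields of Zilber's field. Two obstacles arise in our setting. A single equation in one unknown can involve arbitrarily many exponentials, so the size of an extension says nothing about the number of quantifiers needed to describe it. We use instead its \emph{width}: the largest predimension that has to be reached when the extension is built one generator at a time. This notion is modelled on the path-width of a graph \cite{RS}.

The second obstacle is that quantifiers can define limits at infinity, which are not given to us as solutions of equations. We prove that taking standard parts never raises the predimension, and lowers it strictly when an infinitesimal is present (Proposition \ref{prop:special}). This is a variant of Wilkie's valuation inequality \cite{Wilkie}, and is related to the transfer of Schanuel's property in \cite{KZ}. It serves to keep solutions of equations bounded. Ax's theorem is used for that purpose in \cite{BG} as well, in a different differential field.

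\subsection{Organization of the paper}
Sections \ref{sec:prelim} and \ref{sec:predim} fix the notation and state the results that we quote. Sections \ref{sec:special} and \ref{sec:lift} compare an extension with its standard part. Width is introduced in Section \ref{sec:width}, and in Section \ref{sec:elem} we show that closure in width $k$ implies elementarity in rank $k$. Section \ref{sec:system} analyses the system \eqref{eq:system}. The main results are deduced in Sections \ref{sec:axioms} and \ref{sec:functions}.

\section{Model-theoretic preliminaries}\label{sec:prelim}

Unless otherwise stated, formulas are in the language $L=\{<,0,1,+,-,\cdot,\exp\}$. The \emph{rank} of a formula is the maximal depth to which its quantifiers are nested.

\begin{defn}
For a substructure $A$ of an $L$-structure $M$, we write $A\preceq_kM$ if every sentence of rank at most $k$ with parameters in $A$ has the same truth value in $A$ and in $M$. We denote by $T_k$ the set of universal closures of formulas of rank at most $k$ that hold in $\Rexp$.
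\end{defn}

Clearly $A\preceq_k\Rexp$ implies $A\models T_k$.

\begin{rem}\label{rem:schemes}
The theory $T_0$ is the whole universal theory of $\Rexp$. The theory $T_1$ contains the axioms of real closed fields, the existence of logarithms, and the intermediate value and Rolle theorems for all terms with parameters. The extreme value theorem for terms belongs to $T_2$. The least upper bound axiom for a formula of rank $k$ belongs to $T_{k+3}$.
\end{rem}

By an \emph{ambient model} we mean an elementary extension of $\R_{\mathrm{an},\exp}$, the expansion of $\Rexp$ by all restricted analytic functions. The larger language is needed only for the second part of the next theorem.

\begin{thm}[van den Dries, Macintyre and Marker {\cite[\S\S3 and 5]{DMM}}]\label{thm:DMM}
Every ambient model $M$ is o-minimal. If $\Gamma$ is the value group of its natural valuation, there is a valuation-preserving embedding of ordered fields of $M$ into the Hahn field $\R((\tau^\Gamma))$ under which $e^x=\sum_jx^j/j!$ for every infinitesimal $x$.
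\end{thm}

Given an ambient model $M$, let $M^*$ be the field of germs at $0^+$ of functions definable in $M$, in its full language. By o-minimality $M^*$ is an elementary extension of $M$, hence again an ambient model. The germ $\varepsilon$ of the identity is positive and smaller than every positive element of $M$.

Let $\OO$ be the convex hull of $M$ in $M^*$, let $\mm$ be its maximal ideal, and let $v$ be the associated valuation. Bounded definable germs have limits, so there is a \emph{standard part} map $\st:\OO\to M$. It is a ring homomorphism with kernel $\mm$, it fixes $M$, and it commutes with $\exp$. Note that $x\in\OO$ if and only if $v(e^x)=0$.

\begin{lem}\label{lem:hahn}
The valued field $(M^*,v)$ embeds in a Hahn field $\kk((\tau^G))$, with $\kk$ of characteristic zero and $G$ divisible, in such a way that $e^x=\sum_jx^j/j!$ for all $x\in\mm$.
\end{lem}

\begin{proof}
Embed $M^*$ in $\R((\tau^\Gamma))$ by Theorem \ref{thm:DMM}. The natural values of the units of $\OO$ form a convex subgroup $\Gamma_0$ of the divisible group $\Gamma$. If $G$ is a $\Q$-linear complement of $\Gamma_0$, then $\Gamma=G\times\Gamma_0$ is ordered lexicographically. Hence $\R((\tau^\Gamma))=\kk((\tau^G))$ with $\kk=\R((\tau^{\Gamma_0}))$. For $x\in\mm$, the exponential series has the same sum in both descriptions.
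\end{proof}

\section{Predimension}\label{sec:predim}

Throughout, subspaces of an ambient model, their spans and their dimensions are taken over $\Q$. For a subspace $A$ let $E_A=\Q(A\cup\exp A)$. A \emph{finite extension} of $A$ is a subspace $B\supseteq A$ with $\dim B/A<\infty$. Its \emph{predimension} is
\[
\delta(B/A)=\td(E_B/E_A)-\dim B/A.
\]
For a finite tuple or a finite-dimensional subspace $X$ we put $\delta(X/A)=\delta((A+\spn X)/A)$ and $\delta(X)=\delta(X/0)$. We call $A$ \emph{strong} if $\delta(B/A)\ge0$ for all its finite extensions $B$.

We use the following standard properties, which follow from the corresponding ones for transcendence degree and linear dimension. A single element has predimension at most $1$. Predimension is additive in towers. It is submodular: for finite extensions $B,C$ of $A$,
\begin{equation}\label{eq:submod}
\delta((B+C)/A)+\delta((B\cap C)/A)\le\delta(B/A)+\delta(C/A).
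\end{equation}
Finally, it has \emph{finite character}: if $A$ is the union of a directed family of subspaces $A_i$, then $\delta(X/A)=\delta(X/A_i)$ for all sufficiently large $i$. In particular, a directed union of strong subspaces is strong.

\begin{thm}[{Ax \cite[Theorem 3]{Ax}}]\label{thm:ax}
Let $\Delta$ be a set of derivations of a field $H$ of characteristic zero, with common field of constants $C$. Let $x_1,\dots,x_p\in H$ be $\Q$-linearly independent modulo $C$, and let $y_1,\dots,y_p\in H^\times$ satisfy $Dy_i=y_iDx_i$ for all $D\in\Delta$. Then
\[
\td(C(x,y)/C)\ge p+\rk(Dx_i)_{D\in\Delta,\,i\le p}.
\]
\end{thm}

Let $\ecl$ denote exponential-algebraic closure in $\Rexp$. The closure of a countable set is countable, since it consists of coordinates of isolated solutions of countably many systems.

\begin{thm}[{Kirby \cite[Theorems 1.1 and 1.2]{Kirby}}]\label{thm:kirby}
The operator $\ecl$ is a pregeometry; write $\etd$ for its dimension function. Every $\ecl$-closed set $K\subseteq\R$ is a relatively algebraically closed exponential subfield, and the following hold.
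\begin{enumerate}
\item If $s\in\R\setminus K$, there is a derivation $D$ of $\R$ over $K$ with $Ds=1$ and $De^x=e^xDx$ for all $x$.
\item $\delta(X/K)\ge\etd(X/K)$ for every finite tuple $X$ of reals.
\end{enumerate}
\end{thm}

\section{Standard parts lower the predimension}\label{sec:special}

Fix an ambient model $M$. For a subspace $B\subseteq M^*$ put
\[
\overline B=\st(B\cap\OO)\subseteq M.
\]
We call $B$ \emph{faithful} if $E_B\cap\mm=\{0\}$. In this case $E_B\subseteq\OO$, and $\st$ restricts to an isomorphism of ordered fields $E_B\to E_{\overline B}$. This isomorphism maps $B$ onto $\overline B$ and commutes with $\exp$ on $B$, so it preserves predimensions.

\begin{lem}\label{lem:values}
Let $B\subseteq M^*$ be finite-dimensional and not faithful, and let $q=\dim B/(B\cap\OO)$. Then $E_B^\times$ contains $q+1$ elements whose values are $\Q$-linearly independent.
\end{lem}

\begin{proof}
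If $q=0$, take a non-zero element of $E_B\cap\mm$. Suppose $q>0$. The linear map $y\mapsto v(e^y)$ on $B$ has kernel $B\cap\OO$, so its image has dimension $q$. Elements of distinct values are linearly independent, so we may choose $y_0\in B\setminus\OO$ of largest value.

It suffices to show that $v(y_0)$ is not in that image. If $v(y_0)=v(e^y)$ with $y\in B$, then $y-\log|y_0|\in\OO$. As $\log|y_0|\notin\OO$, we get $y\notin\OO$ and $v(y)=v(\log|y_0|)>v(y_0)$. This contradicts the choice of $y_0$.
\end{proof}

\begin{prop}\label{prop:special}
Let $A$ be a subspace of $M$ and let $B\subseteq M^*$ be a finite extension of $A$. Then
\[
\delta(\overline B/A)\le\delta(B/A),
\]
with equality if and only if $B$ is faithful.
\end{prop}

\begin{proof}
We have seen that equality holds when $B$ is faithful. Assume that it is not.

We first reduce to $A=0$. Write $B=A+X$ with $X$ finite-dimensional, so that $\overline B=A+\overline X$. If $A_1$ is a sufficiently large finite-dimensional subspace of $A$, then $A_1+X$ is not faithful and, by finite character,
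\[
\delta(B/A)=\delta(A_1+X)-\delta(A_1),\qquad
\delta(\overline B/A)=\delta(A_1+\overline X)-\delta(A_1).
\]
Since $\overline{A_1+X}=A_1+\overline X$, we may replace $(A,B)$ by $(0,A_1+X)$.

Let $x_1,\dots,x_p$ be a basis of $B\cap\mm$, let $q=\dim B/(B\cap\OO)$, and let $s=\td(E_{\overline B}/\Q)$. As $\dim B=p+q+\dim\overline B$, we must prove
\begin{equation}\label{eq:goal}
\td(E_B/\Q)\ge p+s+q+1.
\end{equation}
Choose $u_1,\dots,u_s\in E_B\cap\OO$ with algebraically independent standard parts. By Lemma \ref{lem:values}, choose $g_0,\dots,g_q\in E_B^\times$ with linearly independent values.

Regard $M^*$ as a subfield of $H=\kk((\tau^G))$, as in Lemma \ref{lem:hahn}. A derivation $\partial$ of $\kk$ and a linear map $\lambda:G\to\Q$ give derivations of $H$:
\[
D_\partial\Big(\sum c_\gamma\tau^\gamma\Big)=\sum(\partial c_\gamma)\tau^\gamma,\qquad
D_\lambda\Big(\sum c_\gamma\tau^\gamma\Big)=\sum\lambda(\gamma)c_\gamma\tau^\gamma.
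\]
Let $\Delta$ be the set of all of these. Their common constants are the elements of $\kk$ algebraic over $\Q$. They commute with infinite sums, so $De^{x_i}=e^{x_i}Dx_i$ for all $D\in\Delta$. The $x_i$ are linearly independent modulo $\kk$, because their span lies in $\mm$. Put $E'=\Q(x_1,\dots,x_p,e^{x_1},\dots,e^{x_p})$ and $\rho=\rk(Dx_i)_{D\in\Delta,\,i\le p}$. Theorem \ref{thm:ax} gives
\begin{equation}\label{eq:first}
\td(E'/\Q)\ge p+\rho.
\end{equation}

The constant coefficients $c_1,\dots,c_s\in\kk$ of the $u_j$ are algebraically independent, since taking the constant coefficient and taking the standard part are homomorphisms on $\OO$ with the same kernel. Choose derivations $\partial_1,\dots,\partial_s$ of $\kk$ and linear maps $\lambda_0,\dots,\lambda_q$ such that $(\partial_ic_j)$ and $(\lambda_i(vg_j))$ are identity matrices. To each of the corresponding $s+q+1$ derivations $D$ associate the row
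\[
(Du_1,\dots,Du_s,\ Dg_0/g_0,\dots,Dg_q/g_q).
\]
All entries lie in the valuation ring of $H$. The residues of $D_{\partial_i}u_j$, $D_{\lambda_i}u_j$ and $D_{\lambda_i}g_j/g_j$ are $\partial_ic_j$, $0$ and $\lambda_i(vg_j)$ respectively. The residue matrix is thus triangular with ones on the diagonal, and the rows are linearly independent over $H$.

Consequently the restrictions to $E_B$ of the members of $\Delta$ span an $H$-space of derivations $E_B\to H$ of dimension at least $s+q+1$. Those which kill all the $x_i$ form a subspace of codimension $\rho$, and they vanish on $E'$. Hence $\td(E_B/E')\ge s+q+1-\rho$. Adding this to \eqref{eq:first} yields \eqref{eq:goal}.
\end{proof}

\section{Lifting nonsingular zeros}\label{sec:lift}

The first half of the next proof is the usual passage from predimension zero to a nonsingular system, as in \cite{Kirby}.

\begin{lem}\label{lem:lift}
Let $A$ be a subspace of $M$ and let $B\subseteq M^*$ be a faithful finite extension of $A$. Let $C\subseteq M$ be a finite extension of $\overline B$ such that $\delta(C/\overline B)=0$, and $\delta(C'/\overline B)\ge0$ whenever $\overline B\subseteq C'\subseteq C$. Then $B$ has a faithful finite extension $C^*\subseteq M^*$ with $\overline{C^*}=C$.
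\end{lem}

\begin{proof}
Let $y=(y_1,\dots,y_r)$ be a basis of $C$ over $\overline B$, and put $E=E_{\overline B}$. We claim that there is no non-zero derivation $D$ of $E(y,e^y)$ over $E$ with $De^{y_i}=e^{y_i}Dy_i$ for all $i$.

Such a derivation extends to the algebraic extension $E_C$, and then $De^c=e^cDc$ for all $c\in C$. The subspace $C'=C\cap\ker D$ contains $\overline B$, differs from $C$, and satisfies $E_{C'}\subseteq\ker D$. Theorem \ref{thm:ax}, applied to a basis of $C$ over $C'$, gives $\delta(C/C')\ge1$. Hence $\delta(C'/\overline B)\le-1$, contrary to the hypothesis. This proves the claim.

Let $I$ be the ideal of polynomials over $E$ vanishing at $(y,e^y)$. Consider the gradients at $y$ of the functions $P(Y,e^Y)$ for $P\in I$. A vector $\xi\in E(y,e^y)^r$ orthogonal to all of them defines a derivation as above, with $Dy_i=\xi_i$. So $\xi=0$, and there are $P_1,\dots,P_r\in I$ such that $y$ is a nonsingular zero of the system $P_j(Y,e^Y)=0$.

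Replace each coefficient of $P_j$ by its preimage under $\st:E_B\to E$, and call the result $P_j^*$. The implicit function theorem holds in $M$ by transfer. It gives a continuous definable map from a neighbourhood of the tuple of coefficients of the $P_j$ to nonsingular zeros of the corresponding systems, with value $y$ at that tuple. Evaluating this map in $M^*$, we obtain a nonsingular zero $y^*$ of the system $P_j^*(Y,e^Y)=0$ with $\st y^*=y$.

The $r$ polynomials $P_j^*$ have independent gradients at the $2r$-tuple $(y^*,e^{y^*})$, so this tuple has transcendence degree at most $r$ over $E_B$. Put $C^*=B+\spn y^*$. Taking standard parts shows that $\dim C^*/B=r$ and $\overline{C^*}=C$. Therefore
\[
\delta(C^*/A)\le\delta(B/A)=\delta(\overline B/A)=\delta(C/A),
\]
and $C^*$ is faithful by Proposition \ref{prop:special}.
\end{proof}

\section{Extensions of bounded width}\label{sec:width}

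\begin{defn}
Let $k\in\N$ and let $A$ be a subspace of an ambient model $M$. A \emph{$k$-chain} over $A$ is a sequence of subspaces
\[
A=B_0\subseteq B_1\subseteq\dots\subseteq B_l\subseteq M
\]
such that $\dim B_{i+1}/B_i\le1$ and $\delta(B_i/A)\le k$ for all $i$. We then say that $B_l$ has \emph{width at most $k$} over $A$. The subspace $A$ is
\begin{itemize}
\item \emph{$k$-strong} in $M$ if $\delta(B/A)\ge0$ for every $B$ of width at most $k$ over $A$;
\item \emph{$k$-closed} in $M$ if $\delta(B/A)>0$ for every $B\ne A$ of width at most $k$ over $A$.
\end{itemize}
\end{defn}

\begin{rem}\label{rem:field}
A $k$-closed subspace $A$ is a real closed subfield, closed under $\exp$ and under logarithms of positive elements. Indeed, if $x$ or $e^x$ is algebraic over $E_A$, then $\delta(x/A)\le0$. Thus $A\subseteq A+\Q x$ is a $0$-chain, and $x\in A$.
\end{rem}

\begin{lem}\label{lem:inter}
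Let $A$ be $k$-strong and let $B$ have width at most $k$ over $A$. Then $\delta(C/A)\ge0$ whenever $A\subseteq C\subseteq B$.
\end{lem}

\begin{proof}
We may assume that $C$ minimizes $\delta(C/A)$ among the subspaces between $A$ and $B$. Let $(B_i)$ be a $k$-chain ending in $B$. By \eqref{eq:submod} and minimality,
\[
\delta((C\cap B_i)/A)\le\delta(B_i/A)+\delta(C/A)-\delta((C+B_i)/A)\le\delta(B_i/A)\le k.
\]
So $(C\cap B_i)$ is a $k$-chain ending in $C$, and $\delta(C/A)\ge0$.
\end{proof}

\begin{defn}
If $A$ is $k$-strong in $M$, let $\cl_k^M(A)$ be the union of all subspaces $B\subseteq M$ of width at most $k$ over $A$ with $\delta(B/A)=0$.
\end{defn}

\begin{lem}\label{lem:closure}
The set $\cl_k^M(A)$ is a $k$-closed subspace of $M$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the family in the definition. Take $B,C\in\mathcal H$ and a $k$-chain $(C_i)$ ending in $C$. By Lemma \ref{lem:inter} we have $\delta((B\cap C_i)/A)\ge0$, so \eqref{eq:submod} gives
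\[
\delta((B+C_i)/A)\le\delta(C_i/A).
\]
A $k$-chain ending in $B$ can therefore be continued by the spaces $B+C_i$. As $\delta((B+C)/A)\le0$ and $A$ is $k$-strong, $B+C\in\mathcal H$. Thus $\mathcal H$ is directed, and its union $A'$ is a subspace.

Now let $A'+\spn(x_1,\dots,x_i)$, for $0\le i\le l$, be a $k$-chain over $A'$ with $\delta(x_1,\dots,x_l/A')\le0$. By finite character there is $B\in\mathcal H$ such that
\[
\delta(x_1,\dots,x_i/B)=\delta(x_1,\dots,x_i/A')\quad\text{for all }i.
\]
Since $\delta(B/A)=0$, the spaces $B+\spn(x_1,\dots,x_i)$ continue a $k$-chain over $A$ ending in $B$. The last of them has predimension at most $0$ over $A$, so it belongs to $\mathcal H$. Hence all the $x_i$ lie in $A'$.
\end{proof}

\section{Elementarity in bounded rank}\label{sec:elem}

The next proposition says that an element outside a $(k+1)$-closed field can be moved infinitesimally without changing what it generates in width $k$.

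\begin{prop}\label{prop:move}
Let $A$ be $(k+1)$-closed in an ambient model $M$. Let $b\in M\setminus A$, and let $b^*\in\OO$ have standard part $b$. Then there are a $k$-closed subfield $A'$ of $M$ containing $A\cup\{b\}$ and a $k$-closed subfield $A''$ of $M^*$ containing $A\cup\{b^*\}$ such that $\st$ restricts to an $L$-isomorphism $A''\to A'$.
\end{prop}

\begin{proof}
Put $P=A+\Q b$ and $P^*=A+\Q b^*$. Since $A$ is $(k+1)$-closed, $\delta(P/A)=1$. We have $\overline{P^*}=P$ and $\delta(P^*/A)\le1$. By Proposition \ref{prop:special}, $P^*$ is faithful and $\delta(P^*/A)=1$.

If $C\subseteq M$ has width at most $k$ over $P$, then it has width at most $k+1$ over $A$. So $\delta(C/A)\ge1$, that is, $\delta(C/P)\ge0$. Thus $P$ is $k$-strong in $M$.

Let $(B_i)$ be a $k$-chain over $P^*$ in $M^*$, ending in $B$. The quotient of $B_{i+1}\cap\OO$ by $B_i\cap\OO$ embeds in $B_{i+1}/B_i$, so $\dim\overline{B_{i+1}}/\overline{B_i}\le1$. By Proposition \ref{prop:special},
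\[
\delta(\overline{B_i}/P)=\delta(\overline{B_i}/A)-1\le\delta(B_i/A)-1=\delta(B_i/P^*).
\]
Hence $(\overline{B_i})$ is a $k$-chain over $P$, and
\begin{equation}\label{eq:squeeze}
0\le\delta(\overline B/P)\le\delta(B/P^*).
\end{equation}
In particular $P^*$ is $k$-strong in $M^*$. Put
\[
A'=\cl_k^M(P),\qquad A''=\cl_k^{M^*}(P^*).
\]
These are $k$-closed exponential subfields, by Lemma \ref{lem:closure} and Remark \ref{rem:field}.

If $\delta(B/P^*)=0$ above, then equality holds throughout \eqref{eq:squeeze}. So $\overline B\subseteq A'$, and $B$ is faithful by Proposition \ref{prop:special}. It follows that $A''\subseteq\OO$ and that $\st$ is an embedding of ordered exponential fields $A''\to A'$.

To prove surjectivity, let $C\subseteq M$ have width at most $k$ and predimension $0$ over $P$. By Lemmas \ref{lem:inter} and \ref{lem:lift}, $P^*$ has a faithful finite extension $C^*$ with $\overline{C^*}=C$. Pulling back a $k$-chain along the isomorphism $\st:E_{C^*}\to E_C$, we see that $C^*$ has width at most $k$ and predimension $0$ over $P^*$. Thus $C^*\subseteq A''$ and $C\subseteq\st(A'')$.
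\end{proof}

\begin{thm}\label{thm:elem}
If $A$ is $k$-closed in an ambient model $M$, then $A\preceq_kM$.
\end{thm}

\begin{proof}
We argue by induction on $k$, for all ambient models at once. The case $k=0$ is Remark \ref{rem:field}.

Let $A$ be $(k+1)$-closed. It is also $k$-closed, so $A\preceq_kM$. By the Tarski--Vaught argument it suffices to show the following: if $\varphi(x)$ has rank at most $k$ and parameters in $A$, and $\varphi(M)$ is non-empty, then $\varphi(M)$ meets $A$.

Let $b\in M\setminus A$ and let $b^*$ be either of $b\pm\varepsilon$. Take $A'$ and $A''$ as in Proposition \ref{prop:move}. The inductive hypothesis, applied in $M$ and in $M^*$, gives
\[
M\models\varphi(b)\iff A'\models\varphi(b)\iff A''\models\varphi(b^*)\iff M^*\models\varphi(b^*).
\]
By o-minimality $\varphi(M)$ is a finite union of points and intervals, and these equivalences show that $b$ is not one of its boundary points. All its boundary points therefore lie in the ordered field $A$, and so it meets $A$.
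\end{proof}

\section{A system of large width}\label{sec:system}

Fix $k\in\N$, and put $m=k+1$ and $n=2m$. For a real $n\times m$ matrix $a$ and $b\in\R^m$, the system \eqref{eq:system} reads
\begin{equation}\label{eq:matrix}
x+a^{\mathsf T}\exp(ax)=b,
\end{equation}
where $\exp$ acts coordinatewise. It has exactly one real solution, namely the minimizer of the strictly convex coercive function
\[
\tfrac12|x|^2+\sum_{j=1}^n\exp((ax)_j)-b\cdot x.
\]
The Hessian is positive definite, so the solution depends analytically on $(a,b)$. We write $z=ax$ and $w=\exp z$.

\begin{lem}\label{lem:generic}
Let $K\subseteq\R$ be $\ecl$-closed, and suppose that the entries of $a$ and $b$ are $\ecl$-independent over $K$. Let $x$ solve \eqref{eq:matrix}, and put $F_0=K+\spn(a,b)$. Then:
\begin{enumerate}
\item the entries of $a,x,w$ are algebraically independent over $K$;
\item $z_1,\dots,z_n$ are linearly independent modulo $F_0$;
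\item $F_0$ is strong in $\R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu=nm+m$. Since $b$ lies in $\ecl(K,a,x)$, the $\nu$ entries of $a,x$ are $\ecl$-independent over $K$. In particular they are algebraically independent over $K$. Hence the entries of $a,z$ are linearly independent modulo $K$, and $K(a,z)=K(a,x)$. Theorem \ref{thm:kirby}(2) gives
\[
\td(K(a,x,e^a,w)/K)\ge(nm+n)+\nu,
\]
where $e^a$ is taken entrywise. The right-hand side is the number of generators on the left, which proves (1).

Modulo $K$, the entries of $a,z,b$ are polynomials in $a,x,w$ without constant term, with non-empty and pairwise disjoint sets of monomials. This proves (2). For (3), let $X$ be a finite tuple. Then
\[
\delta(X/F_0)=\delta(a,b,X/K)-\delta(a,b/K)\ge\nu-\nu=0.\qedhere
\]
\end{proof}

Given $a$ and $b$, let $x(t)$ be the solution of \eqref{eq:matrix} with right-hand side $b+te_1$, where $e_1=(1,0,\dots,0)$. Put $z(t)=ax(t)$ and $w(t)=\exp z(t)$, and let $Z_t$ be the span of the coordinates of $z(t)$. Thus
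\begin{equation}\label{eq:linear}
x(t)=b+te_1-a^{\mathsf T}w(t),\qquad z(t)=a(b+te_1)-aa^{\mathsf T}w(t).
\end{equation}

\begin{prop}\label{prop:omit}
Let $F_0$ be a strong subspace of $\R$ containing the entries of $a$ and $b$, and let $S$ be a non-empty subset of $F_0$. Suppose that, for each $s\in S$,
\begin{itemize}
\item[(i)] the coordinates of $z(s)$ are linearly independent modulo $F_0$;
\item[(ii)] the entries of $a$ and $w(s)$ are algebraically independent over $\Q$.
\end{itemize}
Then there is a $k$-closed subfield $F$ of $\R$ containing $F_0$ such that:
\begin{enumerate}
\item for $s\in S$, the coordinates of $x(s)$ are algebraically independent over $F$;
\item for $t\in F\setminus S$, we have $x(t)\in F^m$.
\end{enumerate}
\end{prop}

\begin{proof}
By Zorn's lemma, choose $F$ maximal among the strong subspaces of $\R$ that contain $F_0$ and satisfy $F\cap Z_s=\{0\}$ for all $s\in S$.

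\smallskip
\emph{Step 1: the predimension on $Z_s$.}
Fix $s\in S$ and write $z=z(s)$, $w=w(s)$. By \eqref{eq:linear} the coordinates of $z$ lie in $E_F(w)$, so
\[
0\le\delta(Z_s/F)=\td(E_F(w)/E_F)-n.
\]
Thus $w_1,\dots,w_n$ are algebraically independent over $E_F$. Since $a$ has rank $m$ by (ii), the coordinates of $x(s)$ are algebraically independent over $E_F$ too. This gives (1).

We claim that every subspace $Y\subseteq Z_s$ of dimension $r$ satisfies
\begin{equation}\label{eq:profile}
\delta(Y/F)=\min(r,n-r).
\end{equation}
Let $Y$ be spanned by the coordinates of $Qz$, where $Q$ is an integer $r\times n$ matrix of rank $r$. The coordinates of $Qz$ and of $\exp(Qz)$ are rational functions of $w$ over $E_F$. By the Jacobian criterion, their transcendence degree is the dimension of the sum of the row spaces of
\[
Qaa^{\mathsf T}\qquad\text{and}\qquad Q\diag(w)^{-1}.
\]
Let $U\subseteq\R^n$ be the row space of $a^{\mathsf T}$, and let $U'$ be that of $Q\diag(w)^{-1}$. They have dimensions $m$ and $r$. By (ii), $Qa$ has rank $\min(r,m)$. So the row space of $Qaa^{\mathsf T}$ is a subspace of $U$ of that dimension.

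Moreover $U'$ is defined over $\Q(w)$, and $a$ is generic over this field. Hence $U\cap U'=\{0\}$ if $r\le m$, and $U+U'=\R^n$ if $r\ge m$. The transcendence degree is therefore $\min(2r,n)$, which proves \eqref{eq:profile}.

\smallskip
\emph{Step 2: $F$ is $k$-closed.}
Let $B\subseteq\R$ be a finite extension of $F$, let $s\in S$, and put $r=\dim(B\cap Z_s)$. Apply \eqref{eq:submod} to $B$ and $F+Z_s$. Their intersection is $F+(B\cap Z_s)$, their sum has non-negative predimension over $F$, and $\delta(Z_s/F)=0$. By \eqref{eq:profile},
\begin{equation}\label{eq:barrier}
\delta(B/F)\ge\min(r,n-r).
\end{equation}

If $B\ne F$ and $\delta(B/F)\le0$, then $\delta(B/F)=0$ and $B$ is strong. By maximality of $F$, it meets some $Z_s$ non-trivially. With \eqref{eq:barrier} this shows that
\begin{equation}\label{eq:contains}
B\ne F\text{ and }\delta(B/F)\le0\quad\Longrightarrow\quad Z_s\subseteq B\text{ for some }s\in S.
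\end{equation}
Suppose that such a $B$ is the end of a $k$-chain $(B_i)$ over $F$. The numbers $\dim(B_i\cap Z_s)$ go from $0$ to $2m$ in steps of at most one, so one of them equals $m$. For that index \eqref{eq:barrier} gives $\delta(B_i/F)\ge m>k$, a contradiction. Thus $F$ is $k$-closed. In particular $F=E_F$ is an exponential field.

\smallskip
\emph{Step 3: no other solution is omitted.}
Let $t\in F$ and suppose $x(t)\notin F^m$. We must show that $t\in S$. As $a$ has rank $m$, we have $Z_t\not\subseteq F$. By \eqref{eq:linear},
\[
\td(E_{F+Z_t}/F)=\td(F(w(t))/F)\le\dim(F+Z_t)/F,
\]
so $\delta(Z_t/F)\le0$. By \eqref{eq:contains} and a comparison of dimensions, $F+Z_t=F+Z_s$ for some $s\in S$. Writing $x=x(s)$ and $w=w(s)$, we obtain
\[
ax(t)=Qax+c\qquad\text{with }Q\in\mathrm{GL}_n(\Q),\ c\in F^n.
\]

If $h$ is a row vector over $F$ with $ha=0$, then $hQax+hc=0$. By (1) this forces $hQa=0$ and $hc=0$. Thus $Q$ preserves the column space of $a$, and $c=ac'$ for some $c'\in F^m$.

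The condition $\rk(a\mid Qa)\le m$ is given by polynomial equations over $\Q$ in the entries of $a$. By (ii) they hold identically. So $Q$ preserves every $m$-dimensional real subspace of $\R^n$. Since $0<m<n$, it preserves every line, and is multiplication by a scalar $q\in\Q^\times$. Hence
\[
x(t)=qx+c',\qquad w_j(t)=e^{c_j}w_j^{\,q}.
\]
Subtract $q$ times the first equation for $x(s)$ from the first equation for $x(t)$. This gives
\[
\sum_{j=1}^na_{j1}\big(e^{c_j}w_j^{\,q}-qw_j\big)\in F.
\]
The $w_j$ are algebraically independent over $F$, so distinct monomials in them with rational exponents are linearly independent over $F$. As $q$ and the $a_{j1}$ are non-zero, we must have $q=1$ and $e^{c_j}=1$ for all $j$. Then $c=0$ and $x(t)=x(s)$, so $t=s$.
\end{proof}

\section{Non-axiomatizability and undecidability}\label{sec:axioms}

\begin{thm}\label{thm:main}
Let $k\in\N$ and let $S\subseteq\R$ be countable and non-empty. There is a real closed field $F$ with $S\subseteq F\subset\R$, closed under $\exp$ and $\log$, such that:
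\begin{enumerate}
\item $F\preceq_k\Rexp$;
\item for suitable $a,b$ with entries in $F$, the set $F\setminus S$ is defined in $F$ by the formula
\[
\exists x_1\cdots\exists x_{k+1}\ \big(x+a^{\mathsf T}\exp(ax)=b+te_1\big)
\]
in the free variable $t$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K=\ecl(S)$. Since closures of countable sets are countable, we can choose $a$ and $b$ with entries $\ecl$-independent over $K$. Put $F_0=K+\spn(a,b)$. For $s\in S$, the entries of $a$ and $b+se_1$ are again $\ecl$-independent over $K$, and they span $F_0$ over $K$. By Lemma \ref{lem:generic}, the hypotheses of Proposition \ref{prop:omit} hold.

Let $F$ be the resulting field. Then (1) follows from Theorem \ref{thm:elem}. The system in (2) has the unique real solution $x(t)$, and for $t\in F$ this solution lies in $F^m$ exactly when $t\notin S$.
\end{proof}

\begin{cor}\label{cor:strict}
For every $k$, the theory $T_k$ does not imply $T_{k+1}$. Hence $\Texp$ is not axiomatized by universal closures of formulas of bounded rank.
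\end{cor}

\begin{proof}
The sentence saying that \eqref{eq:matrix} is solvable for all $a$ and $b$ belongs to $T_{k+1}$. It fails in the field of Theorem \ref{thm:main}, which is a model of $T_k$.
\end{proof}

\begin{cor}\label{cor:undec}
Let $T$ be a set of $L$-sentences, all provable in $T_k$. Then the set of consequences of $T$ is undecidable.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main} with $S=\Z$, the ring of integers is definable with parameters in a model of $T$. Any theory with such a model is undecidable \cite{TMR}.
\end{proof}

\begin{rem}
By Remark \ref{rem:schemes}, both corollaries apply to the theory of real closed exponential fields with all true universal sentences and the intermediate value, Rolle and extreme value schemes. They still apply after adding the least upper bound scheme for formulas of any fixed rank. These theories do not even prove that existentially definable sets in one variable are finite unions of points and intervals.
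\end{rem}

The conclusion does not depend on the choice of a finite language.

\begin{thm}\label{thm:language}
Let $\ell\in\N$. Let $L'$ extend $L$ by symbols for any collection of relations and total functions defined in $\Rexp$ by parameter-free formulas of rank at most $\ell$. Then the $L'$-theory of $\R$ is not axiomatized by universal closures of $L'$-formulas of bounded rank.
\end{thm}

\begin{proof}
By Theorem \ref{thm:elem}, an $(\ell+1)$-closed subfield of an ambient model is an $L'$-substructure, and the new symbols are defined in it by the given formulas. An $L$-isomorphism between two such subfields is therefore an $L'$-isomorphism.

Now repeat the induction in the proof of Theorem \ref{thm:elem}, applying Proposition \ref{prop:move} with $\ell+1+k$ in place of $k$. It shows that an $(\ell+1+k)$-closed subfield is elementary for $L'$-formulas of rank at most $k$. The proof of Theorem \ref{thm:main} provides an $(\ell+1+k)$-closed subfield of $\R$ which is not a model of $\Texp$.
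\end{proof}

\section{Definable functions of large rank}\label{sec:functions}

\begin{thm}\label{thm:function}
Let $k\ge1$. There is an analytic function $f:\R\to\R$ whose graph is defined in $\Rexp$ by an existential formula with $k$ quantifiers and real parameters, and which has the following property. No restriction of $f$ to a non-empty open interval is definable by a formula of rank less than $k$, whatever real parameters are allowed.
\end{thm}

\begin{proof}
Use the notation of Section \ref{sec:system}, with the entries of $a$ and $b$ chosen $\ecl$-independent, and put $f(t)=x_1(t)$. Its graph is defined by quantifying existentially over $x_2,\dots,x_{k+1}$.

Suppose that a formula $\psi(t,y)$ of rank less than $k$ defines the restriction of $f$ to a non-empty open interval $J$. Let $K$ be the $\ecl$-closure of $a$, $b$ and the parameters of $\psi$. Choose $s\in J\setminus K$ and put $F_0=K+\Q s$. This subspace is strong by Theorem \ref{thm:kirby}(2), as in the proof of Lemma \ref{lem:generic}(3). We check the remaining hypotheses of Proposition \ref{prop:omit} for $S=\{s\}$.

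The entries of $a$ and $b+se_1$ are $\ecl$-independent. So (ii) follows from Lemma \ref{lem:generic}(1), applied over $\ecl(\emptyset)$.

For (i), suppose $q\cdot z(s)-\alpha s\in K$ with $q\in\Q^n$ and $\alpha\in\Q$. Let $D$ be a derivation as in Theorem \ref{thm:kirby}(1), and put $W=\diag(w(s))$. Differentiating the system gives $(I+a^{\mathsf T}Wa)Dx(s)=e_1$. Therefore
\[
q^{\mathsf T}a\,(I+a^{\mathsf T}Wa)^{-1}e_1=\alpha.
\]
By (ii), this is an identity of rational functions in the entries of $a$ and the diagonal entries of $W$. Setting $W=0$ gives $\sum_jq_ja_{j1}=\alpha$, so $q=0$.

Let $F$ be the field given by Proposition \ref{prop:omit}. It contains $s$ and the parameters of $\psi$, and $F\preceq_k\Rexp$ by Theorem \ref{thm:elem}. The true sentence $\exists y\,\psi(s,y)$ has rank at most $k$, so it has a witness in $F$. This witness satisfies $\psi(s,y)$ in $\Rexp$ as well, and so equals $f(s)$. But $f(s)=x_1(s)$ is transcendental over $F$, a contradiction.
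\end{proof}

\begin{rem}
The proof of Theorem \ref{thm:elem} uses up one unit of width for each nested quantifier. It therefore does not cover formulas in which a fixed number of bound variables is reused to arbitrary depth. We do not know whether universal closures of such formulas can axiomatize $\Texp$.
\end{rem}

\end{document}
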